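\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Sun}{\mathrm{Sun}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\Wit}{\mathrm{Wit}}
\newcommand{\GL}{\mathrm{GL}}
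\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ImJ}{\mathrm{Im}\,J}
\newcommand{\CokJ}{\mathrm{Cok}\,J}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Spectral invariants and the Anderson dual]{Spectral invariants in the Anderson dual to bordism theories and the cokernel of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard partition functions of invertible QFT's are built from spectra of Dirac operators and local integrals.
We determine how much of the Anderson dual to framed bordism can be reached by formulas of this kind, allowing arbitrary functions of the spectra of all natural elliptic operators.
The answer is exactly the anomalies of free fermions.
The proof realizes the whole cokernel of $J$ by pairs of isospectral framed manifolds, and shows that at an odd prime $p$ the space $\CokJ$ is a retract of $Q(B\GL_3(\F_p))$.
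It follows that the Kervaire invariant has no spectral formula in dimensions $6$, $14$, $30$, $62$ and $126$.
We also determine the torsion of $\tmf$, and the finite symmetry groups of spin manifolds, for which the same obstruction occurs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the reach of spectral geometry inside the Anderson duals $I\Omega^G$ to the tangential $G$-bordism theories.
Following Freed and Hopkins \cite{FH}, we regard $(I\Omega^G)^{n+1}(X)$ as the group of deformation classes of $n$-dimensional invertible quantum field theories (QFT's).
In the model of Yamashita and Yonekura \cite{YY}, an element is represented by the phase of a partition function, which is an $\R/\Z$-valued function on closed $n$-manifolds.
Yamashita \cite{Y} found a common origin for the familiar ones.
Holonomies, Chern-Simons invariants and eta invariants are differential pushforwards, and their deformation classes are Anderson dual to multiplicative genera.

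We begin with the motivation.
The construction in \cite{Y} also applies to genera such as the Witten genus, or the identity of the sphere spectrum.
For these it produces partition functions, but no analytic formula for them.
So we ask: {\it which elements of $I\Omega^G$ have a partition function that can be computed from spectra and local integrals?}
Bunke \cite{Bu} showed that the bordism invariants formed from eta invariants of twisted Dirac operators detect essentially the first line of the $K$-based Adams spectral sequence.
This leaves room for other operators and for other functions of their spectra, such as determinants, signs of Pfaffians, or multiplicities modulo an integer.
We answer the question for framed manifolds with no restriction on the function.

The setting is as follows.
For $n \ge 1$ we have $(I\Omega^\fr)^{n+1}(\pt) = \Hom(\pi_n^s, \R/\Z)$.
We call $\alpha$ in this group {\it spectral} if its value on a closed connected framed Riemannian manifold is determined by
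\begin{itemize}
\item the spectra of all natural self-adjoint elliptic operators of the underlying Riemannian spin manifold, and
\item the integrals of all natural densities, which may involve the framing.
\end{itemize}
If the operators may also involve the framing, we call $\alpha$ {\it spectral in the wide sense} (Definition \ref{def_spectral}).
The basic examples are the {\it free fermion anomalies}, namely the compositions
\begin{align}\label{eq_fermion}
\bS \xrightarrow{e} \Sigma^{n-3}KO \xrightarrow{\gamma_{KO}} \Sigma^{n+1}I\Z, \qquad e \in KO^{n-3}(\pt),
\end{align}
where $\gamma_{KO} \in IKO^4(\pt)$ is the Anderson self-duality element.
These are the restrictions to framed manifolds of the classes in \cite[Conjecture 9.70]{FH}, and they are the deformation classes of the elements $\Phi_{\mathrm{ABS}}(\widehat{e} \otimes \gamma_{KO})$ of \cite{Y}.
They form a cyclic group.
Its generator $\chi_n$ is the real $e$-invariant for $n \equiv 3 \pmod 4$, the mod $2$ index for $n \equiv 1, 2 \pmod 8$, and zero otherwise.

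Our main result says that there are no other examples.

\begin{thm}[{=Theorem \ref{thm_main_2}}]\label{thm_main}
Let $n \ge 1$.
An element of $(I\Omega^\fr)^{n+1}(\pt)$ is spectral if and only if it is a free fermion anomaly.
If $8 \nmid n$, the same holds for elements which are spectral in the wide sense.
\end{thm}

To prove this we need many isospectral manifolds.
A {\it Sunada pair} consists of two finite coverings $M_\pm \to B$ of a closed manifold whose permutation local systems are isomorphic over $\bC$.
When $B$ is framed, the differences $[M_+] - [M_-]$ form a subgroup $\Sun_n \subset \pi_n^s$.

\begin{thm}[{=Theorem \ref{thm_sunada_2}}]\label{thm_sunada}
Let $n \ge 1$.
\begin{enumerate}
\item If $8 \nmid n$, then $\Sun_n = \ker \chi_n$. If $8 \mid n$, then $\pi_n^s = \Sun_n \oplus \ImJ_n$, where $\ImJ_n \simeq \Z/2$.
In both cases $\Sun_n$ is generated by pairs of connected manifolds.
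\item Let $p$ be an odd prime.
Every $p$-primary element of $\ker\chi_n$ is the difference of the two coverings associated to a principal $\GL_3(\F_p)$-bundle by the points and by the lines of the projective plane over $\F_p$.
Moreover, after localization at $p$, the space $\CokJ$ is a homotopy retract of $Q(B\GL_3(\F_p))$.
\end{enumerate}
\end{thm}

Part (2) is an analogue for $\CokJ$ of the theorem of Kahn and Priddy \cite{KP}, with $\GL_3(\F_p)$ in place of the symmetric group $\Sigma_p$.
In Subsection \ref{subsec_examples} we give the following applications.

\begin{ex}[Subsection \ref{subsec_kervaire}]
In each of the dimensions $6$, $14$, $30$, $62$ and $126$ there are two connected framed manifolds which are isospectral for all natural operators and have different Kervaire invariants.
In dimension $2$, by contrast, the Kervaire invariant is the mod $2$ index.
\end{ex}

\begin{ex}[Subsection \ref{subsec_tmf}]
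Let $A_n$ be the kernel of $\pi_n\tmf \to \pi_n KO[[q]]$.
The differences of the $\tmf$-valued Witten genera of Sunada pairs fill out $A_n$ if $n \not\equiv 3 \pmod{24}$, and vanish if $n \equiv 3 \pmod{24}$.
So spectral geometry sees nothing in $\pi_*\tmf$ beyond the $KO[[q]]$-valued Witten genus and the secondary invariant of Bunke and Naumann \cite{BN}.
\end{ex}

\begin{ex}[Subsection \ref{subsec_spin}]
Let $\Gamma$ be a finite group.
All Sunada pairs of spin manifolds with principal $\Gamma$-bundles are bordant if and only if the Sylow subgroups of $\Gamma$ at odd primes are cyclic.
For every other $\Gamma$, for instance $\Z/3 \times \Z/3$, some element of $(I\Omega^{\Spin})^*(B\Gamma)$ is not given by any combination of spectral invariants, local integrals and characteristic numbers.
\end{ex}

The ingredients of the proof have a long history.
The isospectral construction is Sunada's \cite{Su}, in the form for arbitrary finite group actions used in \cite{Pa} and \cite{BaP}.
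Bartel and Page \cite{BaP} showed that it can change torsion homology.
The Segal conjecture was used to study maps into $\CokJ$ by Feshbach \cite{Fe}, and the relation of Burnside rings to the image of $J$ and to the chromatic filtration was studied by French \cite{Fr} and Szymik \cite{Sz}.
Priddy \cite{Pr} proved multiplicative versions of the Kahn-Priddy theorem.
Our argument applies the Segal conjecture to Sullivan's projection onto $\CokJ$, restricted to the symmetric groups.
This turns the projection into a family of Sunada pairs, which the theorem of Tornehave and Bouc reduces to a short list.

Section \ref{sec_prelim} collects the known results which we use.
In Section \ref{sec_main} we prove the two theorems (Subsection \ref{subsec_proof}) and treat the examples (Subsection \ref{subsec_examples}).
Appendix \ref{app_eight} explains why the dimensions divisible by $8$ are exceptional.
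In those dimensions there is one element for which we do not decide whether it is spectral in the wide sense.

\subsection{Notations and Conventions}
\begin{itemize}
\item A {\it framed Riemannian manifold} is a Riemannian $n$-manifold $M$ with an isometry $\underline{\R}^d \simeq \underline{\R}^{d-n} \oplus TM$, taken up to stabilization. It has an induced spin structure. For a given metric, every stable framing is homotopic to an isometric one.
\item $\bS$ is the sphere spectrum, and $\pi_n^s = \pi_n\bS = \Omega_n^\fr(\pt)$. We write $\eta \in \pi_1^s$ and $\nu \in \pi_3^s$ for the Hopf elements, and $\ImJ_n$ for the image of $J \colon \pi_n\SO \to \pi_n^s$.
\item $X^+$ is $X$ with a disjoint base point. We set $Q = \Omega^\infty\Sigma^\infty$, and $Q_kS^0$ is the component of degree $k$ in $Q(S^0)$.
\item The letter $G$ is reserved for tangential structures. Finite groups are denoted by $H$, $P$, $\Gamma$ and so on.
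\item $A(H)$ is the Burnside ring of $H$. The {\it mark} of $[S_+] - [S_-] \in A(H)$ at a subgroup $K$ is $|S_+^K| - |S_-^K|$. The marks embed $A(H)$ with finite index in the ring of integer-valued functions on conjugacy classes of subgroups.
\end{itemize}

\section{Preliminaries}\label{sec_prelim}

\subsection{Free fermion anomalies on framed manifolds}
The Anderson dual $IE = F(E, I\Z)$ of a spectrum $E$ fits into a natural exact sequence
\begin{align}\label{eq_anderson}
0 \to \Ext(\pi_nE, \Z) \to IE^{n+1}(\pt) \to \Hom(\pi_{n+1}E, \Z) \to 0.
\end{align}
For $n \ge 1$ the groups $\pi_n^s$ are finite, so $(I\Omega^\fr)^{n+1}(\pt) = \Hom(\pi_n^s, \R/\Z)$.
In the model of \cite{YY}, this homomorphism is the phase of the partition function.

\begin{defn}\label{def_chi}
For $n \ge 1$ we define $\chi_n \colon \pi_n^s \to \R/\Z$ as follows.
For $n \equiv 3 \pmod 4$ it is the real $e$-invariant
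\begin{align*}
\pi_n^s \simeq \pi_{n+1}(\bS; \Q/\Z) \to \pi_{n+1}(KO; \Q/\Z) \simeq \Q/\Z.
\end{align*}
For $n \equiv 1, 2 \pmod 8$ it is the Hurewicz map $\pi_n^s \to \pi_nKO \simeq \frac12\Z/\Z$.
Otherwise it is zero.
\end{defn}

\begin{lem}\label{lem_fermion}
The elements \eqref{eq_fermion} are the integer multiples of $\chi_n$.
\end{lem}
\begin{proof}
Since $\gamma_{KO}$ induces an equivalence $KO \simeq \Sigma^4IKO$, these elements form the image of $IKO^{n+1}(\pt)$ under restriction along the unit $\bS \to KO$.
If $n \equiv 3 \pmod 4$, then \eqref{eq_anderson} gives $IKO^{n+1}(\pt) = \Hom(\pi_{n+1}KO, \Z)$.
With coefficients in $\Q/\Z$, a generator induces the isomorphism $\pi_{n+1}(KO; \Q/\Z) \simeq \Q/\Z$, so it restricts to $\pm\chi_n$.
In the other cases $\pi_{n+1}KO$ is finite and $IKO^{n+1}(\pt) = \Ext(\pi_nKO, \Z)$.
The claim then follows from the naturality of \eqref{eq_anderson}.
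\end{proof}

\begin{fact}[{\cite[Theorem 4.14]{APS}, \cite{ASi}}]\label{fact_APS}
Let $M$ be a closed framed Riemannian $n$-manifold and let $D$ be its Dirac operator on complex spinors.
Then, in $\R/\Z$ and up to a universal sign,
\begin{align*}
\chi_n([M]) =
\begin{cases}
\frac12 \dim\ker D & n \equiv 1 \pmod 8, \\
\frac14 \dim\ker D & n \equiv 2 \pmod 8, \\
\frac12\left(\overline{\eta}(D) - \int_M \mathrm{CS}(\widehat{A})\right) & n \equiv 3 \pmod 8, \\
\overline{\eta}(D) - \int_M \mathrm{CS}(\widehat{A}) & n \equiv 7 \pmod 8.
\end{cases}
\end{align*}
Here $\overline{\eta}(D) \in \R$ is the reduced eta invariant, and $\mathrm{CS}(\widehat{A})$ is the Chern-Simons form comparing the Levi-Civita connection with the trivial connection of the framing.
\end{fact}

\subsection{The cokernel of $J$ and Burnside rings}
We fix a prime $p$.
In the next statement everything is localized at $p$.
Let $SF = Q_1S^0$, and let $BO_\otimes$ be the component of $1$ in $\Omega^\infty KO$.
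Both are grouplike $H$-spaces under multiplication, and the unit of $KO$ induces an $H$-map $u \colon SF \to BO_\otimes$.
We identify $SF$ with $Q_0S^0$ by translation.

\begin{fact}[{Adams, Quillen, Sullivan; see \cite{Ad} and \cite[Chapter V, \S 4]{May}}]\label{fact_J}
\leavevmode
\begin{enumerate}
\item There are a space $J_p$ and based maps $\varepsilon \colon SF \to J_p$, $s \colon J_p \to SF$ and $\pi \colon J_p \to BO_\otimes$ with $\varepsilon s \simeq \mathrm{id}$ and $\pi\varepsilon \simeq u$.
The homotopy fiber of $\varepsilon$ is denoted by $\CokJ$, so that $SF \simeq \CokJ \times J_p$.
\item For $n \ge 2$ we have
\begin{align*}
\pi_n^s = \pi_n\CokJ \oplus \ImJ_n \oplus \langle\mu_n\rangle.
\end{align*}
If $p = 2$ and $n \equiv 1, 2 \pmod 8$, then $\mu_n$ has order $2$ and $\chi_n(\mu_n) \ne 0$. Otherwise $\mu_n = 0$.
\item Let $n \ge 2$. If $n \equiv 3 \pmod 4$, then $\chi_n$ is injective on $\ImJ_n$.
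If $p = 2$ and $n \equiv 0, 1 \pmod 8$, then $\ImJ_n \simeq \Z/2$. Otherwise $\ImJ_n = 0$.
\item The composition $\Spin \xrightarrow{J} SF \xrightarrow{u} BO_\otimes$ is null-homotopic, by the Atiyah-Bott-Shapiro orientation.
\end{enumerate}
\end{fact}

\begin{fact}[{Barratt, Priddy, Quillen \cite{BP}}]\label{fact_BPQ}
There is a map $b \colon B\Sigma_\infty \to Q_0S^0$ which is an isomorphism on integral homology.
Hence $\Sigma^\infty b$ is an equivalence.
\end{fact}

A finite $H$-set $S$ defines a stable map $\Sigma^\infty BH^+ \to \bS$, the transfer of the covering $EH \times_H S \to BH$ followed by the projection to a point.
This gives a ring homomorphism $A(H) \to \bS^0(BH)$.
It is compatible with pullback along homomorphisms, and it takes induction to transfer.
We use the same letter for an element of $A(H)$ and for its image.
An element of cardinality zero is also regarded as a map $\Sigma^\infty BH \to \bS$.

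\begin{fact}[{Carlsson \cite{Ca}, Atiyah-Segal \cite{ASe}}]\label{fact_segal}
Let $P$ be a finite $p$-group, and let $I(P) \subset A(P)$ and $IO(P) \subset RO(P)$ be the augmentation ideals.
Then
\begin{align*}
[\Sigma^\infty BP, \bS] \simeq I(P) \otimes \Z_p, \qquad [\Sigma^\infty BP, KO] \simeq IO(P) \otimes \Z_p.
\end{align*}
For any finite group $H$, the unit $\bS \to KO$ takes the class of an $H$-set $S$ to the class of the representation $\R[S]$.
\end{fact}

An element of the kernel of $A(H) \to RO(H)$ is called a {\it Brauer relation}.
Equivalently, it is an element whose marks vanish at all cyclic subgroups.

\begin{fact}[{Tornehave \cite{To}, Bouc \cite{Bo}; see also \cite[Section 5]{BD}}]\label{fact_bouc}
Every Brauer relation of a finite $p$-group is an integer combination of relations obtained by inflation and induction from subquotients $P_0$ with the following relations.
\begin{enumerate}
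\item $P_0 = \Z/p \times \Z/p$, with $[P_0/1] - \sum_{|C| = p}[P_0/C] + p[P_0/P_0]$.
\item $P_0$ is the Heisenberg group of order $p^3$, or $p = 2$ and $P_0$ is dihedral of order at least $8$, with
\begin{align*}
\delta = [P_0/K_1] - [P_0/K_1Z] - [P_0/K_2] + [P_0/K_2Z].
\end{align*}
Here $Z$ is the center, and $K_1, K_2$ are non-conjugate non-central subgroups of order $p$.
\end{enumerate}
\end{fact}

\section{Spectral invariants and the Anderson duality}\label{sec_main}

Subsections \ref{subsec_spectral} and \ref{subsec_brauer} translate the problem into one about Brauer relations.
We prove Theorems \ref{thm_main} and \ref{thm_sunada} in Subsection \ref{subsec_proof}, and give the applications in Subsection \ref{subsec_examples}.

\subsection{Preliminary--Spectral elements and Sunada pairs}\label{subsec_spectral}

\begin{defn}\label{def_spectral}
Fix $n \ge 1$.
\begin{enumerate}
\item A {\it natural operator} assigns to every Riemannian spin $n$-manifold a formally self-adjoint elliptic differential operator of positive order, acting on the bundle associated to a fixed unitary representation of $\Spin(n)$.
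It is required to be compatible with open embeddings which preserve the structure.
A {\it framed natural operator} is defined in the same way on framed Riemannian manifolds.
\item A {\it natural density} assigns a smooth density to every framed Riemannian $n$-manifold, compatibly with open embeddings which preserve the structure.
\item An element $\alpha \in (I\Omega^\fr)^{n+1}(\pt)$ is {\it spectral} if $\alpha([M]) = \alpha([M'])$ for all closed connected framed Riemannian manifolds $M$ and $M'$ on which every natural operator has the same eigenvalues, with multiplicities, and every natural density has the same integral.
It is {\it spectral in the wide sense} if this holds with framed natural operators in place of natural operators.
\end{enumerate}
\end{defn}

A spectral element is spectral in the wide sense.
We assume neither continuity nor additivity of the function which computes $\alpha$ from these data.

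\begin{defn}\label{def_sunada}
Let $G$ be a tangential structure and $X$ a space.
A {\it Sunada pair} of $G$-manifolds over $X$ consists of a closed $G$-manifold $B$ with a map to $X$ and two finite coverings $q_\pm \colon M_\pm \to B$ such that the local systems $(q_+)_*\bC$ and $(q_-)_*\bC$ are isomorphic.
The $G$-structures, the maps to $X$ and all geometric data on $M_\pm$ are pulled back from $B$.
We denote by $\Sun_n \subset \pi_n^s$ the set of classes $[M_+] - [M_-]$ of Sunada pairs of framed $n$-manifolds.
\end{defn}

Taking disjoint unions and exchanging the two coverings, we see that $\Sun_n$ is a subgroup.
The next lemma is Sunada's argument \cite{Su}.

\begin{lem}\label{lem_sunada}
On the two members of a Sunada pair of framed Riemannian manifolds, every framed natural operator has the same spectrum and every natural density has the same integral.
In particular $\Sun_n \subset \ker\chi_n$.
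\end{lem}
\begin{proof}
The maps $q_\pm$ are local isomorphisms.
So the operator on $M_\pm$ is the operator on $B$ twisted by the flat bundle $(q_\pm)_*\bC$, and an isomorphism of the flat bundles conjugates one operator into the other.
The two coverings have the same degree over each component of $B$, so the integrals agree.
The last statement follows from Fact \ref{fact_APS}.
\end{proof}

\begin{rem}\label{rem_general}
The proof applies to any $G$ and $X$, and to operators and densities which involve connections and maps to $X$.
Since $(q_+)_*[M_+] = (q_-)_*[M_-]$ as cycles, the two members also have the same characteristic numbers and Chern-Simons invariants.
Thus the holonomy, Chern-Simons and fermion theories of \cite[Subsection 3.4]{Y} all take equal values on them.
\end{rem}

\subsection{Sunada pairs in terms of Brauer relations}\label{subsec_brauer}

Let $B$ be a closed $G$-manifold with a map to $BH \times X$, and let $S$ be a finite $H$-set.
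In bordism, the transfer is given by passing to the covering manifold.
So the map $S \wedge \mathrm{id} \colon \Sigma^\infty BH^+ \wedge X^+ \to \Sigma^\infty X^+$ sends $[B]$ to the class of the associated covering of $B$ with fiber $S$.
If $\Theta = [S_+] - [S_-]$ is a Brauer relation, the two coverings form a Sunada pair, and
\begin{align}\label{eq_difference}
[M_+] - [M_-] = (\Theta \wedge \mathrm{id})_*[B] \in \Omega_n^G(X).
\end{align}
Conversely, every Sunada pair with connected base is of this form, where $H$ is the monodromy group of $M_+ \sqcup M_- \to B$.

We single out some Brauer relations between transitive sets.

\begin{defn}\label{def_list}
For a prime $p$ we define a list $\mathcal{H}_p$ of finite groups $H$, each with an element $\theta_H \in A(H)$.
\begin{itemize}
\item For every $p$ the list contains $H = \GL_3(\F_p)$.
The element $\theta_H$ is the set of points minus the set of lines of the projective plane over $\F_p$.
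\item For $p = 2$ it also contains $H = \PSL_2(\F_\ell)$ for all primes $\ell \equiv 1 \pmod 8$.
We set $\theta_H = [H/V_1] - [H/V_2]$, where $V_1$ and $V_2$ represent the two conjugacy classes of Klein four-subgroups.
\end{itemize}
\end{defn}

For the second item we use Dickson's description of $\PSL_2(\F_\ell)$ with $\ell \equiv 1 \pmod 8$ \cite[II, \S 8]{Hu}.
Its Sylow $2$-subgroups are dihedral, all its involutions are conjugate, and it has two classes of Klein four-subgroups, each with normalizer $\Sigma_4$.

Each $\theta_H$ is a Brauer relation.
In the first case, a matrix is conjugate to its transpose, so it fixes equally many points and lines.
In the second case, $V_1$ and $V_2$ meet every conjugacy class of $H$ in equally many elements.

\begin{lem}\label{lem_basic}
For each relation in Fact \ref{fact_bouc} there is an embedding of $P_0$ into some $H \in \mathcal{H}_p$ such that $\theta_H$ restricts to a multiple of that relation by an integer prime to $p$.
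\end{lem}
\begin{proof}
Let $U \subset \GL_3(\F_p)$ be the upper unitriangular group, which is the Heisenberg group.
Let $K_1$, $K_2$ and $Z$ be its root subgroups in the positions $(1,2)$, $(2,3)$ and $(1,3)$.
The automorphisms of $U$ act doubly transitively on the conjugacy classes of non-central subgroups of order $p$, so it suffices to treat this choice of $K_1$ and $K_2$.
The orbits of $U$ on the points are $U/U$, $U/K_2Z$ and $U/K_1$, and those on the lines are $U/U$, $U/K_1Z$ and $U/K_2$.
Hence $\theta_H|_U = \delta$.

Next let $P_0 = K_1Z \simeq \Z/p \times \Z/p$.
It fixes one point, and the other points form one orbit $P_0/C$ for each subgroup $C$ of order $p$.
It fixes the $p+1$ lines through the fixed point and permutes the other $p^2$ lines freely.
So $\theta_H|_{P_0}$ is the negative of the relation in Fact \ref{fact_bouc} (1).

Finally let $P_0$ be dihedral of order $2^m$ with $m \ge 3$.
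Choose a prime $\ell \equiv 1 + 2^m \pmod{2^{m+1}}$.
Then $P_0$ is a Sylow $2$-subgroup of $H = \PSL_2(\F_\ell)$.
Up to conjugacy the Klein four-subgroups of $P_0$ are $K_1Z$ and $K_2Z$, so these represent the two classes in $H$.
Up to the sign of $\theta_H$ we may take $V_i = K_iZ$.
The marks of $\theta_H$ at $V_1$ and $V_2$ are $6$ and $-6$.
The marks of $\delta$ there are $-2$ and $2$, because $V_i$ has index $2$ in its normalizer in $P_0$.
Both elements have mark zero at all other classes of subgroups of $P_0$.
Hence $\theta_H|_{P_0} = -3\delta$.
\end{proof}

\begin{prop}\label{prop_factor}
Localize at $p$.
Let $\Gamma$ be a finite group, and let $f \colon \Sigma^\infty B\Gamma \to \bS$ be a map whose composition with $\bS \to KO$ is null.
Then $f$ is a finite sum
\begin{align*}
f = \sum_{H \in \mathcal{H}_p} \theta_H \circ g_H, \qquad g_H \colon \Sigma^\infty B\Gamma \to \Sigma^\infty BH.
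\end{align*}
\end{prop}
\begin{proof}
By the transfer, $\Sigma^\infty B\Gamma$ is a $p$-local retract of $\Sigma^\infty BP$ for a Sylow $p$-subgroup $P$.
So we may assume that $\Gamma = P$.
The homology of $\Sigma^\infty BP$ is $p$-power torsion.
Hence $[\Sigma^\infty BP, Y]$ does not change when a spectrum $Y$ is localized or completed at $p$, and it is a $\Z_p$-module, naturally in $Y$.
The maps of the required form therefore make up a $\Z_p$-submodule of $[\Sigma^\infty BP, \bS]$.

By Fact \ref{fact_segal} and the flatness of $\Z_p$, the map $f$ is a $\Z_p$-combination of Brauer relations of $P$.
By Fact \ref{fact_bouc} and Lemma \ref{lem_basic}, it is then a $\Z_p$-combination of elements $\mathrm{Ind}_K^P\,\psi^*\theta_H$, where $K \subset P$ is a subgroup and $\psi \colon K \to H$ is a homomorphism to some $H \in \mathcal{H}_p$.
Such an element is the composition
\begin{align*}
\Sigma^\infty BP^+ \xrightarrow{\mathrm{transfer}} \Sigma^\infty BK^+ \xrightarrow{B\psi} \Sigma^\infty BH^+ \to \Sigma^\infty BH \xrightarrow{\theta_H} \bS.
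\end{align*}
Its restriction to the summand $\Sigma^\infty BP$ has the required form.
\end{proof}

\subsection{The construction and the proof}\label{subsec_proof}

For a prime $p$ we set
\begin{align}\label{eq_T}
T_n(p) := \sum_{H \in \mathcal{H}_p} (\theta_H)_*\,\pi_n(\Sigma^\infty BH)_{(p)} \subset \pi_n^s.
\end{align}
The groups $\pi_n(\Sigma^\infty BH)$ are finite, and we identify their localizations with their $p$-primary parts.

\begin{lem}\label{lem_connected}
For $n \ge 2$, the group $T_n(p)$ is generated by the differences of Sunada pairs of connected framed manifolds.
\end{lem}
\begin{proof}
Represent $y \in \pi_n(\Sigma^\infty BH)$ by a nonempty closed framed manifold $B$ with a map to $BH$.
We can attach a framed $1$-handle to $B \times [0,1]$ between any two points, and extend the map over it along any path in $BH$.
After finitely many such steps, $B$ is connected and $\pi_1B \to H$ is surjective.
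Since $\theta_H$ is a difference of two transitive $H$-sets, both associated coverings are connected.
Their difference is $(\theta_H)_*y$ by \eqref{eq_difference}.
\end{proof}

The following proposition is the key step.
It converts self-maps of the space $SF$ into Sunada pairs.
The self-maps need not respect any $H$-space structure.

\begin{prop}\label{prop_key}
Localize at $p$.
Let $\varphi \colon SF \to SF$ be a based map such that $u\varphi$ is null-homotopic.
Then $\varphi_*(\pi_n^s) \subset T_n(p)$ for all $n \ge 1$.
If $p$ is odd and $H = \GL_3(\F_p)$, then $\varphi$ factors up to homotopy through
\begin{align*}
\Omega^\infty\theta_H \colon Q(BH) \to Q_0S^0 \simeq SF.
\end{align*}
\end{prop}
\begin{proof}
Regard $\varphi$ as a self-map of $Q_0S^0$, and let $\varphi^\flat \colon \Sigma^\infty Q_0S^0 \to \bS$ be its adjoint.
Set
\begin{align*}
f := \varphi^\flat \circ \Sigma^\infty b \colon \Sigma^\infty B\Sigma_\infty \to \bS.
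\end{align*}
By assumption the composition of $f$ with $\bS \to KO$ is null.
So Proposition \ref{prop_factor} applies to the restriction $f_N$ of $f$ to $B\Sigma_N$, for every $N$.

Let $x \in \pi_nQ_0S^0$.
By Fact \ref{fact_BPQ}, the stable class $\Sigma^\infty x \in \pi_n(\Sigma^\infty Q_0S^0)$ is the image of a class $y \in \pi_n(\Sigma^\infty B\Sigma_N)$ for some $N$.
Then
\begin{align*}
\varphi_*x = \varphi^\flat \circ \Sigma^\infty x = f_N \circ y = \sum_H \theta_H \circ (g_H \circ y) \in T_n(p).
\end{align*}

Now let $p$ be odd, so that $\mathcal{H}_p = \{H\}$.
Exhaust $B\Sigma_\infty$ by finite subcomplexes $X_1 \subset X_2 \subset \cdots$, each contained in some $B\Sigma_N$.
For every $i$, the set of classes $g \in [\Sigma^\infty X_i, \Sigma^\infty BH]$ with $\theta_H g = f|_{X_i}$ is finite and nonempty.
The inverse limit of these sets is therefore nonempty.
By the Milnor exact sequence we get $g \colon \Sigma^\infty B\Sigma_\infty \to \Sigma^\infty BH$ such that $\theta_H g - f$ vanishes on every $X_i$.
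The groups $[\Sigma^\infty \Sigma X_i, \bS]$ are finite, so their $\lim^1$ is zero and $\theta_H g = f$.
Thus $\varphi^\flat = \theta_H \circ g \circ (\Sigma^\infty b)^{-1}$, and passing to adjoints gives the factorization.
\end{proof}

\begin{thm}[{=Theorem \ref{thm_sunada}}]\label{thm_sunada_2}
Let $n \ge 1$.
\begin{enumerate}
\item If $8 \nmid n$, then $\Sun_n = \ker \chi_n$. If $8 \mid n$, then $\pi_n^s = \Sun_n \oplus \ImJ_n$, where $\ImJ_n \simeq \Z/2$.
In both cases $\Sun_n$ is generated by pairs of connected manifolds.
\item Let $p$ be an odd prime.
Every $p$-primary element of $\ker\chi_n$ is the difference of the two coverings associated to a principal $\GL_3(\F_p)$-bundle by the points and by the lines of the projective plane over $\F_p$.
Moreover, after localization at $p$, the space $\CokJ$ is a homotopy retract of $Q(B\GL_3(\F_p))$.
\end{enumerate}
\end{thm}

\begin{proof}
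Since $\chi_1$ is injective, we may assume that $n \ge 2$.
We localize at a prime $p$ and apply Proposition \ref{prop_key} to two maps.

The first is the projection
\begin{align*}
r := \mathrm{id} \cdot (s\varepsilon)^{-1} \colon SF \to SF,
\end{align*}
formed with the multiplication of $SF$.
We have $us\varepsilon \simeq \pi\varepsilon s\varepsilon \simeq \pi\varepsilon \simeq u$, and $u$ is an $H$-map.
So $ur$ is null-homotopic.
If $i \colon \CokJ \to SF$ is the inclusion of the fiber, then $\varepsilon i$ is null, so $ri \simeq i$.
Proposition \ref{prop_key} gives
\begin{align}\label{eq_cokJ}
\pi_n\CokJ \subset T_n(p).
\end{align}
For odd $p$ it also shows that $i \simeq ri$ factors through $Q(B\GL_3(\F_p))$.
The map $i$ has a left homotopy inverse by Fact \ref{fact_J} (1), so $\CokJ$ is a homotopy retract of that space.

The second map is defined for $p = 2$ by
\begin{align*}
\varphi \colon SF \xrightarrow{u} BO_\otimes \xrightarrow{V \mapsto V - \det V} B\SO \xrightarrow{\widetilde{\eta}} \Spin \xrightarrow{J} SF.
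\end{align*}
Here multiplication by $\eta$ defines a map $\Omega^\infty KO \to \Omega^{\infty+1}KO \simeq \mathrm{O}$.
Its restriction to the simply connected space $B\SO$ lifts to $\Spin$, and $\widetilde{\eta}$ is the lift.
By Fact \ref{fact_J} (4), $u\varphi$ is null-homotopic.
Let $n \equiv 1 \pmod 8$, so that $n \ge 9$.
Then $u_*\mu_n$ generates $\pi_nKO$, the second arrow is an isomorphism on $\pi_n$, and $\eta \colon \pi_nKO \to \pi_{n+1}KO$ is an isomorphism.
So $\varphi_*\mu_n$ generates $\ImJ_n$, and
\begin{align}\label{eq_imJ}
\ImJ_n \subset T_n(2) \qquad \text{for } n \equiv 1 \pmod 8,\ n \ge 9.
\end{align}

Set $T_n = \bigoplus_p T_n(p)$.
By Lemmas \ref{lem_connected} and \ref{lem_sunada} we have $T_n \subset \Sun_n \subset \ker\chi_n$.
Suppose that $8 \nmid n$.
By Fact \ref{fact_J} (2) and (3), together with \eqref{eq_cokJ} and \eqref{eq_imJ}, we have $\pi_n^s = T_n + L$ for a subgroup $L$ on which $\chi_n$ is injective.
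Namely, $L = \ImJ_n$ if $n \equiv 3 \pmod 4$, and $L = \langle\mu_n\rangle$ otherwise.
It follows that $T_n = \Sun_n = \ker\chi_n$.

Suppose that $8 \mid n$.
Then \eqref{eq_cokJ} gives $\pi_n^s = T_n + \ImJ_n$.
By Proposition \ref{prop_eight} in the appendix, $\Sun_n \cap \ImJ_n = 0$.
Hence $T_n = \Sun_n$ and the sum is direct.

In both cases, Lemma \ref{lem_connected} completes the proof of (1).
For odd $p$ we have shown that the $p$-primary part of $\ker\chi_n$ is $T_n(p)$, which by \eqref{eq_difference} is the first statement of (2).
\end{proof}

In the dimensions divisible by $8$, one element remains.
For it we use manifolds which are even isometric.

\begin{lem}\label{lem_double}
Let $n$ be a positive multiple of $8$.
There are closed connected framed Riemannian $n$-manifolds $M_1$ and $M_2$ which are isomorphic as Riemannian spin manifolds, on which every natural density has the same integral, and such that $[M_1] - [M_2]$ generates $\ImJ_n$.
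\end{lem}
\begin{proof}
Let $\rho \in \pi_{n-1}^s$ be the image under $J$ of a generator of $\pi_{n-1}\SO$.
The composition of this generator with $\eta$ generates $\pi_n\SO$, so $\eta\rho$ generates $\ImJ_n$.
Let $Y_1$ and $Y_2$ be two copies of $S^1 \times S^{n-1}$ with product framings.
In both, the circle has its invariant framing.
The framing of the sphere represents $\rho$ in $Y_1$, and extends over the disk in $Y_2$.
Thus $[Y_1] = \eta\rho$ and $[Y_2] = 0$.
Since $S^{n-1}$ has a unique spin structure, $Y_1$ and $Y_2$ are the same spin manifold.

Form the framed connected sum $N = Y_1 \# S^n \# Y_2$, attaching the two copies in the same way at two disks of $S^n$ which are exchanged by a rotation through the angle $\pi$.
The rotation extends to an involution $\tau$ of $N$ which exchanges $Y_1$ and $Y_2$.
It preserves the orientation and the isomorphism class of the spin structure.
Choose a $\tau$-invariant metric on $N$, and make the framing isometric by a homotopy.

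Let $M_i \to N$ be the connected double covering which is nontrivial only along the circle of $Y_i$.
Then $\tau$ lifts to an isomorphism $M_1 \to M_2$ of Riemannian spin manifolds.
The integral of a natural density over either $M_i$ is twice its integral over $N$.
The coverings extend over the trace of the connected sum, and the connected double covering of the invariantly framed circle is again invariantly framed.
Therefore $[M_1] = [Y_1] + 2[Y_2] = \eta\rho$ and $[M_2] = 2[Y_1] + [Y_2] = 0$.
\end{proof}

\begin{thm}[{=Theorem \ref{thm_main}}]\label{thm_main_2}
Let $n \ge 1$.
An element of $(I\Omega^\fr)^{n+1}(\pt)$ is spectral if and only if it is a free fermion anomaly.
If $8 \nmid n$, the same holds for elements which are spectral in the wide sense.
\end{thm}
\begin{proof}
The free fermion anomalies are spectral by Lemma \ref{lem_fermion} and Fact \ref{fact_APS}.
Conversely, let $\alpha$ be spectral in the wide sense.
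By Lemma \ref{lem_sunada} it takes equal values on the members of any Sunada pair of connected manifolds.
By Theorem \ref{thm_sunada_2} (1) it vanishes on $\Sun_n$.

If $8 \nmid n$, then $\alpha$ vanishes on $\ker\chi_n$.
So it is a character of the finite cyclic group $\chi_n(\pi_n^s) \subset \R/\Z$, and hence a multiple of $\chi_n$.
If $8 \mid n$ and $\alpha$ is spectral, then it also vanishes on $\ImJ_n$ by Lemma \ref{lem_double}.
So $\alpha = 0$.
In both cases Lemma \ref{lem_fermion} completes the proof.
\end{proof}

\subsection{Examples}\label{subsec_examples}

\subsubsection{The Kervaire invariant}\label{subsec_kervaire}
For $n \equiv 2 \pmod 4$, the Kervaire invariant is an element of order at most $2$ in $(I\Omega^\fr)^{n+1}(\pt)$.
For $n = 2$ it is $\chi_2$.
It is also nonzero for $n = 6$, $14$, $30$, $62$ and $126$; see \cite{LWX} for the last case and for references to the others.

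\begin{prop}\label{prop_kervaire}
For $n = 6$, $14$, $30$, $62$ and $126$ there is a Sunada pair of connected framed $n$-manifolds with different Kervaire invariants.
\end{prop}
\begin{proof}
These dimensions are congruent to $6$ modulo $8$, so $\chi_n = 0$.
By Theorem \ref{thm_sunada_2}, the differences of connected Sunada pairs generate $\pi_n^s$.
A nonzero homomorphism cannot vanish on all of them.
\end{proof}

\begin{ex}
In dimension $6$ a disconnected pair is easy to write down.
Apply the relation in Fact \ref{fact_bouc} (1) to the center of $S^3 \times S^3$.
With left-invariant framings, we get the Sunada pair
\begin{align*}
M_+ &= (S^3 \times S^3) \sqcup \SO(3)^2 \sqcup \SO(3)^2, \\
M_- &= \SO(4) \sqcup (S^3 \times \SO(3)) \sqcup (\SO(3) \times S^3).
\end{align*}
Here $[S^3] = \nu$, the class $[\SO(3)]$ is an even multiple of $\nu$, and $[\SO(4)] = 0$ (see \cite{Os}).
Since $2\nu^2 = 0$, we get $[M_+] = \nu^2$ and $[M_-] = 0$.
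The class $\nu^2$ has Kervaire invariant one.
\end{ex}

\subsubsection{The Witten genus}\label{subsec_tmf}
Here we consider the multiplicative genus $\Wit \colon MT\mathrm{String} \to \tmf$ \cite{AHR}.
Let $A_n$ be the kernel of $\pi_n\tmf \to \pi_nKO[[q]]$.
It is the subgroup of elements annihilated by a power of $c_4$.
It is finite, has only $2$- and $3$-torsion, and vanishes for $n \le 2$ \cite{BR}.

For $n \equiv 3 \pmod 4$, the invariant of Bunke and Naumann \cite{BN} has the following homotopy-theoretic description.
Lift $x \in A_n$ to $\pi_{n+1}(\tmf; \Q/\Z)$, map the lift to $\pi_{n+1}(KO[[q]]; \Q/\Z)$, and take its class modulo the image of $\pi_{n+1}\tmf \otimes \Q$.
We denote the result by $\mathrm{bn}(x)$.
In \cite{BN} it is related to eta invariants.

\begin{fact}\label{fact_tmf}
\leavevmode
\begin{enumerate}
\item If $n \not\equiv 3 \pmod{24}$, then $A_n$ is contained in the image of $\pi_n^s \to \pi_n\tmf$.
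This is due to Behrens, Mahowald and Quigley \cite{BMQ} at the prime $2$, and to Belmont and Shimomura \cite{BS} at the prime $3$.
\item If $n \equiv 3 \pmod{24}$, then $\mathrm{bn}$ is injective on $A_n$ \cite{BN}, \cite{TY}.
\end{enumerate}
\end{fact}

\begin{prop}\label{prop_tmf}
The set of differences $\Wit(M_+) - \Wit(M_-)$ of Sunada pairs of string $n$-manifolds is $A_n$ if $n \not\equiv 3 \pmod{24}$, and is zero if $n \equiv 3 \pmod{24}$.
\end{prop}
\begin{proof}
By \eqref{eq_difference}, such a difference is a sum of elements $x = (\mathrm{id} \wedge \Theta)_*y$, where $\Theta$ is a Brauer relation of a finite group $H$ and $y \in \pi_n(\tmf \wedge BH)$.
The map $\Theta$ becomes null after smashing with any $KO$-module, because its image in $KO^0(BH)$ is zero.
Hence $x \in A_n$.
Moreover $y$ is torsion, so it lifts to $\widehat{y} \in \pi_{n+1}(\tmf \wedge BH; \Q/\Z)$.
Then $(\mathrm{id} \wedge \Theta)_*\widehat{y}$ is a lift of $x$ whose image in $\pi_{n+1}(KO[[q]]; \Q/\Z)$ vanishes.
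If $n \equiv 3 \pmod{24}$, this gives $\mathrm{bn}(x) = 0$, and so $x = 0$ by Fact \ref{fact_tmf} (2).

Now let $n \not\equiv 3 \pmod{24}$ and $x \in A_n$. We may assume that $n \ge 4$.
By Fact \ref{fact_tmf} (1), $x$ is the image of some $z \in \pi_n^s$.
By Fact \ref{fact_J} (2) and \eqref{eq_cokJ}, we can write
\begin{align*}
z = z_1 + z_2 + z_3, \qquad z_1 \in \Sun_n, \quad z_2 \in \ImJ_n, \quad z_3 \in \langle\mu_n\rangle.
\end{align*}
For $n \ge 4$ the map $\pi_n\mathrm{String} \to \pi_n\SO$ is surjective, so the framed sphere representing $z_2$ bounds a disk as a string manifold.
Thus $z_2$ maps to zero in $\pi_n\tmf$.
Both $z$ and $z_1$ map to zero in $\pi_nKO[[q]]$, while a nonzero $\mu_n$ does not.
So $z_3 = 0$, and $x$ is the image of $z_1$.
\end{proof}

By Remark \ref{rem_general}, for $n \not\equiv 3 \pmod{24}$ a character of $\pi_n\tmf$ which is nonzero on $A_n$ defines an invertible theory on string manifolds with no spectral formula.
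This remains so if the operators and densities use a geometric string structure.

\subsubsection{Spin manifolds with a finite symmetry group}\label{subsec_spin}

\begin{prop}\label{prop_spin}
For a finite group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item The two members of every Sunada pair of spin manifolds over $B\Gamma$ have the same class in $\Omega^{\Spin}_*(B\Gamma)$.
\item For every odd prime $p$, the Sylow $p$-subgroups of $\Gamma$ are cyclic.
\end{enumerate}
\end{prop}
\begin{proof}
Say that a spectrum $E$ satisfies $(*)$ if
\begin{align*}
(\Theta \wedge \mathrm{id})_* \colon E_*(BH \times B\Gamma) \to E_*(B\Gamma)
\end{align*}
is zero for every Brauer relation $\Theta$ of every finite group $H$.
This condition passes to wedges, retracts and suspensions.
By \eqref{eq_difference}, statement (1) means that $M\Spin_{(p)}$ satisfies $(*)$ for all $p$.
Every $ko$-module satisfies $(*)$, since $\Theta$ maps to zero in $ko^0(BH) = KO^0(BH)$.
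By \cite{ABP}, $M\Spin_{(2)}$ is a wedge of connective covers of $KO_{(2)}$ and suspensions of $H\F_2$, so it satisfies $(*)$.
For odd $p$, both $M\Spin_{(p)}$ and $MU_{(p)}$ are wedges of suspensions of the Brown-Peterson spectrum.
It remains to show that, for odd $p$, the spectrum $MU_{(p)}$ satisfies $(*)$ if and only if a Sylow $p$-subgroup $P \subset \Gamma$ is cyclic.

Suppose that $P$ is cyclic.
Let $W$ be the cofiber of $MU \to KU \wedge MU$.
By the Hattori-Stong theorem \cite{St}, this map is a split injection on homotopy groups.
So $\pi_*W$, like $\pi_*MU$, is torsion-free and concentrated in even degrees.
The Atiyah-Hirzebruch spectral sequence then shows that the reduced groups $\widetilde{W}_*(BP)$ and $\widetilde{MU}_*(BP)$ of the classifying space are concentrated in odd degrees.
The boundary map between them vanishes, so $MU_*(BP) \to (KU \wedge MU)_*(BP)$ is injective.
The same holds $p$-locally for $B\Gamma$, which is a stable retract of $BP$.
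Since $KU \wedge MU_{(p)}$ is a $ko$-module, $MU_{(p)}$ satisfies $(*)$.

Suppose that $P$ is not cyclic.
Since $p$ is odd, $P$ contains a subgroup $V \simeq \Z/p \times \Z/p$.
Choose $\Theta \in A(\Gamma)$ whose mark is nonzero at $V$ and zero at every cyclic subgroup.
It is a Brauer relation.
Let $t$ be the self-map of $\Sigma^\infty B\Gamma^+$ given by the diagonal followed by $\Theta \wedge \mathrm{id}$.
Assume that $MU_{(p)}$ satisfies $(*)$.
Then $t$ is zero on $MU_{(p)}$-homology.
By Landweber exactness it is zero on $E$-homology, where $E$ is the Morava $E$-theory of height $2$ at $p$, with maximal ideal $(p, u_1) \subset \pi_0E$.
For $a \ge 1$ put $F = E/(p^a, u_1^a)$.
The two cofiber sequences defining $F$ show that $t^2$ is zero on $E/p^a$-homology, and that $t^4$ is zero on $F$-homology.

Let $\xi \in E^0(BV)$ be the image of $\Theta^4|_V$.
The Kronecker pairing with $\xi$ is the composition
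\begin{align*}
F_*(BV) \to F_*(B\Gamma) \xrightarrow{t^4} F_*(B\Gamma) \to \pi_*F,
\end{align*}
so it is zero.
The $K(2)$-localization of $E \wedge BV^+$ is a finite free $E$-module, because $K(2)_*(BV)$ is finite-dimensional and even \cite[Section 8]{HS}.
Thus $E^*(BV)$ is finite free, and the pairing identifies $F_*(BV)$ with $\Hom_{\pi_*E}(E^*(BV), \pi_*F)$.
It follows that $\xi \in (p^a, u_1^a)E^0(BV)$ for all $a$, so $\xi = 0$.
On the other hand, by the transfer formula \cite[Theorem D]{HKR}, the generalized character of $\xi$ at a pair of generators of $V$ is the fourth power of the mark of $\Theta$ at $V$.
This is nonzero, a contradiction.
\end{proof}

If (2) fails, choose a character of $\Omega_n^{\Spin}(B\Gamma)$ which separates the members of a Sunada pair.
It defines an element of $(I\Omega^{\Spin})^{n+1}(B\Gamma)$.
By Remark \ref{rem_general}, its partition function is not determined by spectra, local integrals and characteristic numbers together, even if the operators are twisted by arbitrary representations of $\Gamma$.

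\appendix
\section{Dimensions divisible by eight}\label{app_eight}

In this appendix we show that the pair in Lemma \ref{lem_double} cannot be replaced by a Sunada pair.
This was used for the directness of the sum in Theorem \ref{thm_sunada_2} (1).

Let $L$ be the $K(1)$-local sphere at the prime $2$.
There is a fiber sequence
\begin{align}\label{eq_K1}
\Sigma^{-1}KO^\wedge_2 \xrightarrow{\partial} L \to KO^\wedge_2 \xrightarrow{\psi^3 - 1} KO^\wedge_2,
\end{align}
and the $2$-primary part of $\ImJ_n$ injects into $\pi_nL$ \cite[Section 8]{Ra}.

\begin{prop}\label{prop_eight}
If $n$ is a positive multiple of $8$, then $\Sun_n$ maps to zero in $\pi_nL$.
In particular $\Sun_n \cap \ImJ_n = 0$.
\end{prop}
\begin{proof}
By \eqref{eq_difference} and the transfer to Sylow subgroups, it suffices to consider $\Theta \circ y$, where $\Theta$ is a Brauer relation of a finite $2$-group $P$ and $y \in \pi_n(\Sigma^\infty BP)$.
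As in the proof of Proposition \ref{prop_factor}, maps out of $\Sigma^\infty BP$ are not affected by completing the target at $2$.
The image of $\Theta$ in $KO^0(BP)$ is zero.
By \eqref{eq_K1}, its image in $L^0(BP)$ is $\partial w$ for some $w \in KO^{-1}(BP)$.

By \cite{ASe}, $KO^{-1}(BP)$ is the completion of the finite group $KO_P^{-1}(\pt)$.
The latter is generated by the classes $\eta \cdot [W]$, with $W$ an irreducible representation of real type.
Hence $w = \eta w'$ for some $w' \in KO^0(BP)$, and the image of $\Theta \circ y$ in $\pi_nL$ is $\partial(\eta \langle w', y \rangle)$.
The element $\langle w', y \rangle \in \pi_nKO \simeq \Z$ is torsion because $y$ is.
So it is zero.
\end{proof}

\begin{rem}
For $8 \mid n$, exactly one nonzero element of $(I\Omega^\fr)^{n+1}(\pt)$ vanishes on $\Sun_n$.
By Theorem \ref{thm_main_2} it is not spectral.
We do not know whether it is spectral in the wide sense.
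\end{rem}

\end{document}
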